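# Multidimensional Stability of Navier–Stokes Shocks of Every Mach Number for Gases with Large Adiabatic Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the shock profiles of a viscous, heat-conducting ideal gas satisfy the uniform Evans condition at every Mach number and in every space dimension, provided that the adiabatic exponent is large enough in terms of the Prandtl number and the ratio of the viscosities. The proof combines weighted symmetrizers for the adjoint problem with an exact solution of a limiting eigenvalue problem by hypergeometric functions.

## 1 Introduction

The theory of multidimensional viscous shocks and boundary layers ([ZS], [Z], [MZ1], [GMWZ]) derives long time stability and the small viscosity limit from a spectral hypothesis on the profile. Our purpose is to verify this hypothesis, with no restriction on the strength of the shock, for the Navier–Stokes equations in $\mathbb R^d$, $d\ge2$:

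$$
(1.1)\qquad
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\Sigma(\nabla u),\\
&\partial_t\big(\rho(e+\tfrac12|u|^2)\big)+\operatorname{div}\big(\rho(e+\tfrac12|u|^2)u+pu\big)=\operatorname{div}\big(\Sigma(\nabla u)u\big)+\kappa\Delta T .
\end{aligned}
$$

Here $p=(\gamma-1)\rho e$, $e=c_vT$ and $\Sigma(J)=\mu(J+J^t)+(\nu-2\mu)(\operatorname{tr}J)\operatorname{Id}$. The conductivity $\kappa>0$, the shear viscosity $\mu$ and the longitudinal viscosity $\nu$ are constants. We assume that $0<\mu\le\nu$, which holds whenever $\mu>0$ and the bulk viscosity is nonnegative.

Each upstream Mach number $M\in(1,\infty)$ determines a planar shock profile [Gi]. After linearization and a Fourier–Laplace transform, one obtains a differential system in the normal variable. It depends on the Laplace frequency $\lambda$ and on the length $k\ge0$ of the tangential wave vector. Its decaying solutions correspond to the zeros of the *Evans function* $D(\lambda,k)$. With $K=|\lambda|+k$, the *uniform Evans condition* consists of two requirements, both for $\operatorname{Re}\lambda\ge0$:

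$$(1.2)\qquad D(\lambda,k)\neq0\quad\text{when }K>0,$$

$$(1.3)\qquad |D(\lambda,k)|\ge cK\quad\text{when }K\text{ is small}.$$

The second one can be checked by means of the expansion

$$(1.4)\qquad D(\lambda,k)=\beta D_0(\lambda,k)+o(K),$$

where $D_0$ is the Lopatinski determinant of the inviscid shock and $\beta$ is a transversality coefficient ([ZS], [Z]). The uniformity of (1.4) rests on the continuity of stable subspaces, which Métivier and Zumbrun [MZ2] proved under minimal assumptions for strictly parabolic viscosities. Condition (1.2) involves the whole profile and has no such reduction. We prove the following.

**Theorem 1.1.** *There is $\delta_0>0$ such that, if*

$$(1.5)\qquad \gamma^{-1/2}+\frac{\nu c_v}{\kappa}\le\delta_0,$$

*then every shock profile of (1.1) satisfies the uniform Evans condition, for all $M\in(1,\infty)$ and all $d\ge2$.*

In terms of the Prandtl number $\mathrm{Pr}=\gamma c_v\mu/\kappa$, one has $\nu c_v/\kappa=\gamma^{-1}(\nu/\mu)\mathrm{Pr}$. Thus, for any given $\mathrm{Pr}$ and $\nu/\mu$, all shocks are stable as soon as $\gamma$ is large. The same is true when the coefficients are given by Stokes' relation and Eucken's formula. For these gases, nonlinear stability of planar shocks and the small viscosity limit for curved shocks follow with no spectral assumption and no bound on the Mach number (Corollary 3.4).

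Erpenbeck [E] and Majda [Ma] showed that inviscid ideal gas shocks are stable at all amplitudes. Humpherys, Lyng and Zumbrun [HLZ] asked whether this remains true with viscosity. They gave numerical evidence for $\gamma=5/3$ and $7/5$, with $M\ge1.035$, and left the proof open. The analytical results for systems in several dimensions concern weak shocks: see [FS] for Laplacian viscosity, and [WW], [HX] for the Navier–Stokes equations. In one dimension, He and Huang [HH] treated isentropic shocks of any amplitude, and Humpherys [H] recently treated sufficiently strong shocks of (1.1) for $1<\gamma<3$ and a range of transport coefficients. To our knowledge, Theorem 1.1 is the first proof of multidimensional stability of the entire family of shocks of (1.1), for any value of the parameters.

The answer it gives to the question of [HLZ] is partial in $\gamma$. The constant $\delta_0$ comes from a compactness argument, and we do not reach the values $5/3$ and $7/5$. Under (1.5) the density ratio of a shock is close to one, whereas its pressure and temperature ratios take all values in $(1,\infty)$.

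The main observation is that the limit of the eigenvalue problem as $\gamma\to\infty$ is exactly solvable, for all amplitudes and frequencies. Its Evans function is a quotient of Gamma functions. The passage to the limit is singular, because the rescaled viscosities tend to zero, and the problem also degenerates at both ends of the Hugoniot curve. As $M\to1$ the shock becomes characteristic. As $M\to\infty$ the upstream temperature vanishes and $D_0$ acquires a zero at a glancing frequency. We first set up the profiles and the symmetrizer, then state the result for the adjoint problem, and finally treat these regimes in turn.

## 2 Profiles and symmetrizers

Consider a standing profile depending on $x=x_1$, with flow from left to right and no tangential velocity. Write $v=1/\rho$. We choose the units so that the mass flux is $1$, $\kappa/c_v=1$ and $v_-+v_+=2$. Then $u=ve_1$, and $\nu$ now denotes the dimensionless ratio in (1.5). Set

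$$\varepsilon=\gamma^{-1/2},\qquad \delta=\varepsilon+\nu .$$

Below, $\delta$ is small. Constants $C$, $c$ and symbols $O(\cdot)$ do not depend on $\varepsilon,\mu,\nu$ or on the shock.

The profile equations are $\nu v'=v+p-C_1$ and $e'=e-\frac12v^2+C_1v-C_2$. The sum of the two equilibrium values of $v$ is $2\gamma C_1/(\gamma+1)$, so that $C_1=1+\varepsilon^2$. Introduce $q$ and the squared sound speed $\Theta$ by

$$v=1-\varepsilon^2q,\qquad \Theta=\gamma pv=\gamma(\gamma-1)e .$$

The end states are $q_\pm=\pm a$ and $\Theta_\pm=(1\pm a)(1\mp\varepsilon^2a)$. Since $M^2=(1+\varepsilon^2a)/(1-a)$, the shocks are parametrized by $a\in(0,1)$. The equations become

$$(2.1)\qquad \nu q'=1+q-\rho\Theta,\qquad \Theta'+\nu vq'=\tfrac12(1+\varepsilon^2)(a^2-q^2).$$

By Gilbarg's theorem [Gi], there is a connection, unique up to translation, and it satisfies $q'>0$ and $\Theta'>0$. It joins an unstable node to a saddle and is therefore transversal. We normalize it by $q(0)=0$.

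**Lemma 2.1.** *Uniformly for $a\in(0,1)$,*

$$q'=\tfrac12(1+O(\delta))(a^2-q^2),\quad \Theta'=(1+O(\delta))q',\quad \Theta=(1+O(\delta))(1+q),\quad |q''|\le Caq'.$$

*Proof.* Let $g=vq'/(a^2-q^2)$. Because $\Theta'>0$, we have $0<\nu g<1$. Eliminating $\Theta=v(1+q)-\nu vq'$ from (2.1) gives

$$\nu g'=Bg+2\nu\rho qg^2-\tfrac12(1+\varepsilon^2),\qquad B=\nu+\rho(1-\varepsilon^2-2\varepsilon^2q)=1+O(\delta).$$

Fix $C$ large. If $g\ge\frac12+C\delta$ at some $x\ge0$, then $g$ increases without bound. If $g\le\frac12-C\delta$ there, then $g$ becomes negative. Both are impossible. The interval $|g-\frac12|\le C\delta$ is also invariant for decreasing $x$, so $g$ lies in it for all $x$.

This gives the first two assertions. The third follows by integration from $-\infty$. Finally, $g'$ is bounded and satisfies $\nu g''=(1+O(\delta))g'+O(q')$. Hence $|g'|\le C\sup q'\le Ca^2$, which implies the last assertion. $\square$

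From now on $\nabla=(\partial_x,ik)$, $\Delta=\partial_x^2-k^2$, and $\Sigma$ acts on complex $2\times2$ matrices. The following system, for $z=(\zeta,\alpha,\psi)\in\mathbb C\times\mathbb C^2\times\mathbb C$, will be the principal part of the adjoint problem:

$$
(2.2)\qquad
\begin{aligned}
&\lambda\rho\zeta-\zeta'-\varepsilon\rho\Theta\operatorname{div}\alpha=f_0,\\
&\lambda\rho\alpha-\alpha'-\varepsilon\rho\nabla\zeta-\rho\Theta\nabla\psi-\operatorname{div}\Sigma(\nabla\alpha)=f+\operatorname{div}\Sigma(F),\\
&\lambda\rho\psi-\psi'-(1-\varepsilon^2)\rho\operatorname{div}\alpha-\Delta\psi=f_3 .
\end{aligned}
$$

With $\tilde\Theta=\Theta/(1-\varepsilon^2)$, define the Hermitian forms

$$E(z)=\Theta^{-1}|\zeta|^2+|\alpha|^2+\tilde\Theta|\psi|^2,\qquad S(z)=E(z)+2\rho\operatorname{Re}\big(\bar\alpha_1(\varepsilon\zeta+\Theta\psi)\big).$$

We denote by $S_x$ the form obtained by differentiating the coefficients of $S$.

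**Lemma 2.2.** *Let $\operatorname{Re}\lambda\ge0$, and let $w>0$ be smooth, with $w$ and $w'/w$ bounded. If $z$ solves (2.2), and $z$ and $F$ decay exponentially together with their derivatives, then*

$$
(2.3)\qquad
\begin{aligned}
&\int w'S(z)+wS_x(z)+w\big(\Theta|\nabla\psi|^2+|\Sigma(\nabla\alpha)|^2\big)\\
&\qquad\le2\operatorname{Re}\int w\big(\Theta^{-1}f_0\bar\zeta+f\cdot\bar\alpha+\tilde\Theta f_3\bar\psi\big)
+C\int\frac{|(w\Theta)'|^2}{w\Theta}|\psi|^2+\nu\frac{|w'|^2}{w}|\alpha|^2+\nu w|F|^2 .
\end{aligned}
$$

*Proof.* Multiply the three equations by $2w\bar\zeta/\Theta$, $2w\bar\alpha$ and $2w\tilde\Theta\bar\psi$, integrate, and take real parts. The terms of order at most one on the left give $\int 2(\operatorname{Re}\lambda)w\rho E+w'S+wS_x$.

The map $\Sigma$ is self-adjoint, with eigenvalues $0$, $2\mu$ and $2(\nu-\mu)$. Hence $2\nu\,\Sigma(J):\bar J\ge|\Sigma(J)|^2$. The second order terms and the term in $F$ therefore contribute at least

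$$\int 2w\tilde\Theta|\nabla\psi|^2+\frac w\nu|\Sigma(\nabla\alpha)|^2-2|(w\tilde\Theta)'||\psi'||\psi|-2\big(|w'||\alpha|+w|F|\big)|\Sigma(\nabla\alpha)|-4\nu|w'||F||\alpha| .$$

Young's inequality gives (2.3). $\square$

## 3 The main result

After a rotation, the tangential wave vector is parallel to $e_2$. The velocity components $\dot u_j$ with $j\ge3$ then decouple and solve $\lambda\rho\dot u_j+\dot u_j'=\mu\Delta\dot u_j$. This equation has no nonzero decaying solution when $\operatorname{Re}\lambda\ge0$. Thus it suffices to prove (1.2) for $d=2$.

We work with the transposed problem. Let $(\dot\rho,\dot u,\dot e)$ be a perturbation proportional to $e^{\lambda t-ikx_2}$. Test the four linearized conservation laws against $(z_0,z_1,z_2,z_3)e^{ikx_2}$, and put

$$\varepsilon\zeta=z_0+vz_1+(e+\tfrac12v^2)z_3,\qquad \alpha=(z_1+vz_3,\ z_2),\qquad \psi=\varepsilon^2z_3 .$$

Let $z=(\zeta,\alpha,\psi)$, and let $Z=(\eta,y,\chi)$ denote the same combinations of the derivatives $z_j'$. Explicitly,

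$$(3.1)\qquad \eta=\zeta'+\varepsilon(q'\alpha_1-\tilde\Theta'\psi),\qquad y=\alpha'+q'\psi e_1,\qquad \chi=\psi' .$$

Let $J=\nabla\alpha+q'\psi\,e_1\otimes e_1$ be the matrix with columns $y$ and $ik\alpha$, and let $\Sigma_0=\operatorname{diag}(\nu,\nu-2\mu)$. After one integration by parts, the pairing is the integral of

$$
\begin{aligned}
&\lambda(\varepsilon\dot\rho\zeta+\rho\dot u\cdot\alpha+\gamma\rho\dot e\psi)-(\varepsilon v\dot\rho\eta+\dot u\cdot y+\gamma\dot e\chi)-\varepsilon\rho\,\dot u\cdot(\eta,ik\zeta)\\
&\qquad-\big(\dot p\operatorname{Id}-\Sigma(\nabla\dot u)\big):J-\dot u\cdot(\rho\Theta+q'\Sigma_0)\nabla\psi+\gamma\nabla\dot e\cdot\nabla\psi .
\end{aligned}
$$

Here $\dot p=\varepsilon^2\Theta\dot\rho+(\gamma-1)\rho\dot e$, and $\nabla$ acts on the dotted quantities as $(\partial_x,-ik)$. The transposed system is therefore

$$
(3.2)\qquad
\begin{aligned}
&\lambda\rho\zeta-\eta-\varepsilon\rho\Theta\operatorname{tr}J=0,\\
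&\lambda\rho\alpha-y-\varepsilon\rho(\eta,ik\zeta)-(\rho\Theta+q'\Sigma_0)\nabla\psi-\operatorname{div}\Sigma(J)=0,\\
&\lambda\rho\psi-\chi-(1-\varepsilon^2)\rho\operatorname{tr}J-\Delta\psi=0,
\end{aligned}
$$

where $\operatorname{tr}J=y_1+ik\alpha_2$ and

$$(3.3)\qquad \operatorname{div}\Sigma(J)=\begin{pmatrix}\nu y_1'+(\nu-\mu)iky_2-\mu k^2\alpha_1\\ \mu y_2'+(\nu-\mu)iky_1-\nu k^2\alpha_2-\mu ikq'\psi\end{pmatrix}.$$

It is a first order $7\times7$ system for $(z,y,\chi)$.

**Lemma 3.1 (Spectral analysis at the end states).** *When $\operatorname{Re}\lambda\ge0$ and $K>0$, each of the two limiting matrices of this system has three eigenvalues in $\{\operatorname{Re}\xi<0\}$ and four in $\{\operatorname{Re}\xi>0\}$.*

*Proof.* For a solution proportional to $e^{\xi x}$, put $s=\lambda\rho_\pm-\xi$, $n=k^2-\xi^2$ and $P_\pm=\rho_\pm^2\Theta_\pm$. Taking the curl and the divergence of the second equation, one finds the characteristic equation

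$$(3.4)\qquad (s+\mu n)\big(s(s+n)(s+\nu n)+P_\pm n(s+\varepsilon^2n)\big)=0 .$$

If $\xi$ is imaginary, then $n\ge0$ and $\operatorname{Re}s\ge0$. For $n>0$ all the roots $s$ have negative real part, by the Routh–Hurwitz inequality $(1+\nu)(\nu n+P_\pm)>\varepsilon^2P_\pm$. For $n=0$ we get $\xi=k=\lambda=0$. Thus there is no imaginary eigenvalue, and we may count them as $\lambda\to+\infty$. They are then asymptotic to $\lambda\rho$, $\pm\sqrt{\lambda\rho}$, $\pm\sqrt{\lambda\rho/\nu}$ and $\pm\sqrt{\lambda\rho/\mu}$. $\square$

Since the splitting is the same at both ends, the eigenvalue problem is Fredholm of index zero [P]. Hence, for $\operatorname{Re}\lambda\ge0$ and $K>0$, one has $D(\lambda,k)=0$ if and only if (3.2) has a nonzero solution which decays exponentially at $\pm\infty$. We call such a solution a *mode*. Its derivatives decay exponentially as well.

**Theorem 3.2.** *There is $\delta_0>0$ such that (3.2) has no mode when $\delta\le\delta_0$, $0<a<1$, $\operatorname{Re}\lambda\ge0$ and $K>0$.*

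**Remark 3.3.** Theorem 3.2 is the statement (1.2), and it implies Theorem 1.1. Indeed, the expansion (1.4) holds for (1.1), uniformly in the direction of $(\lambda,k)$ ([Z], [GMWZ]), and $\beta\ne0$ by transversality. Majda's criterion [Ma] for $|D_0|\ge cK$ reads $\gamma M_+^2(\rho_+/\rho_--1)<1$, where $M_+$ is the downstream Mach number. Its left hand side equals $1-p_-/p_+$. Thus (1.3) holds, with a constant which depends on the shock.

The theorems of [Z] and [GMWZ] state that, for (1.1), the uniform Evans condition implies respectively i) and ii) below. Condition (1.5) does not involve the state of the gas, so Theorem 1.1 applies to all the planar shocks tangent to a curved front.

**Corollary 3.4.** *Assume (1.5).*

*i) For every planar shock profile and $s$ large enough, perturbations which are small in $L^1\cap H^s(\mathbb R^d)$ give global solutions of (1.1) which converge to the profile in $L^2\cap L^\infty$ as $t\to\infty$.*

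*ii) Consider a piecewise smooth solution of the Euler equations on $[0,T]\times\mathbb R^d$ with one curved Lax shock, in the regularity class of [GMWZ] and of any strength. It is the limit, as $h\to0$, of smooth solutions on $[0,T]$ of (1.1) with coefficients $(h\mu,h\nu,h\kappa)$.*

## 4 Strategy of the proof

The symmetrizer disposes of high frequencies and of weak shocks, with thresholds which do not depend on $\delta$.

**Theorem 4.1.** *There are $\delta_1,K_0,a_0>0$ such that, for $\delta\le\delta_1$, $\operatorname{Re}\lambda\ge0$ and $K>0$, the existence of a mode implies that $K\le K_0$ and $a\ge a_0$.*

What remains is a bounded set of parameters. As in [HLZ], we compactify it by including the infinite Mach number $a=1$. When $\delta=0$ we have $\rho=1$, $\Theta=1+q$ and $q=a\tanh(ax/2)$. This is the limit of Rankine's profile for an inviscid heat-conducting gas. The system (3.2) becomes

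$$(4.1)\qquad (\lambda-\partial_x)\zeta=0,\quad (\lambda-\partial_x)\alpha=\nabla\big((1+q)\psi\big),\quad (\lambda-\partial_x-\Delta)\psi=\operatorname{div}\alpha+q'\psi .$$

Its exponents at $\pm\infty$ are $\lambda$, counted twice, and the roots $\xi^\pm_1,\xi^\pm_2,\xi^\pm_3$ of the monic cubics

$$\mathcal P_\pm(\xi)=(\lambda-\xi)^2+(1\pm a+\lambda-\xi)(k^2-\xi^2).$$

**Theorem 4.2.** *Let $0<a\le1$, $\lambda\in i\mathbb R$ and $K>0$. The roots can be labelled so that*

$$(4.2)\qquad \operatorname{Re}\xi_1^+<0<\operatorname{Re}\xi_j^+,\qquad \operatorname{Re}\xi_1^-\le-a,\qquad \operatorname{Re}\xi_j^-\ge0\qquad(j=2,3).$$

*Every nonzero solution of (4.1) which tends to zero at $+\infty$ can be normalized so that $\psi\sim e^{\xi_1^+x}$ at $+\infty$. Then $\psi\sim\mathcal D\,e^{\xi_1^-x}$ at $-\infty$, where*

$$(4.3)\qquad \mathcal D=\prod_{j=2,3}\frac{\Gamma\big(1+\frac{\xi_j^+-\xi_1^+}{a}\big)\,\Gamma\big(\frac{\xi_j^--\xi_1^-}{a}\big)}{\Gamma\big(2+\frac{\xi_j^--\xi_1^+}{a}\big)\,\Gamma\big(\frac{\xi_j^+-\xi_1^-}{a}-1\big)}\ \ne0 .$$

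The coefficient $\mathcal D$ is the Evans function of the limiting problem. Together with a separate study of low frequencies, it leads to the next result.

**Theorem 4.3.** *For all $a_0,K_0>0$ there is $\delta_2>0$ such that there is no mode when $\delta\le\delta_2$, $a_0\le a<1$, $\lambda\in i\mathbb R$ and $0<K\le K_0$.*

*Proof of Theorem 3.2 assuming Theorems 4.1 and 4.3.* Let $\delta_0=\min(\delta_1,\delta_2)$, and fix the gas and the shock. The two theorems exclude zeros of $D$ with $\lambda\in i\mathbb R$ and $K>0$.

Suppose that there is a zero with $\operatorname{Re}\lambda>0$, and let $k_1\le K_0$ be the supremum of the values of $k$ for which this happens. Since $D$ is continuous, and analytic in $\lambda$, such zeros persist under small changes of $k$. In particular $k_1>0$. By Theorem 4.1 and compactness, there is a zero $(\lambda_1,k_1)$ with $\operatorname{Re}\lambda_1\ge0$. It is not imaginary, so it persists for some $k>k_1$. This is a contradiction. $\square$

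## 5 Proof of Theorem 4.1

**a)** By (3.1), a mode solves (2.2) with

$$(5.1)\qquad |f_0|+|f_3|+|F|\le Cq'(|\alpha|+|\psi|),\qquad |f|\le Cq'(|\alpha|+|\psi|+|\nabla\psi|).$$

Let $\ell=(a+q)/2a$ and $h=\ell'/\ell$. Lemma 2.1 and the inequality $a+q\le1+q$ give

$$0<h\le1,\qquad |h'|\le Ch,\qquad q'+\Theta'\le Ch\Theta .$$

These bounds are uniform, although $\Theta_-\to0$ as $a\to1$. They imply that $|S_x|\le ChE$. Moreover $S\ge\frac12E-C\Theta|\psi|^2$. By (5.1),

$$2\big|\Theta^{-1}f_0\bar\zeta+f\cdot\bar\alpha+\tilde\Theta f_3\bar\psi\big|+C\nu|F|^2\le ChE+\tfrac12\Theta|\nabla\psi|^2,$$

where we have used that $|\zeta||\psi|\le E$. We apply (2.3) with $w=\ell^m$, so that $w'=mhw$:

$$\int\big(\tfrac m2-C-C\nu m^2\big)hwE+\tfrac12w\Theta|\nabla\psi|^2\le Cm^2\int hw\Theta|\psi|^2 .$$

Fix $m$ large, and then take $\delta$ small. We obtain

$$(5.2)\qquad \int hwE+w\Theta|\nabla\psi|^2\le C\int hw\Theta|\psi|^2 .$$

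Thus $\psi\not\equiv0$ and $k^2\le C$. Next, multiply the last equation of (2.2) by $hw\Theta\bar\psi$, and integrate by parts in the terms $\Delta\psi$ and $\operatorname{div}\alpha$. Since $|(hw\Theta)'|\le Chw\Theta$, this yields

$$|\lambda|\int hw\Theta|\psi|^2\le C\int hwE+w\Theta|\nabla\psi|^2 .$$

With (5.2), we get $|\lambda|\le C$. This proves the bound $K\le K_0$.

**b)** Suppose now that $a$ is small. Then $q'\le a^2$, and both $\rho$ and $\Theta$ are $1+O(a)$. Hence $S(z)=S_0(z)+O(a)|z|^2$, where

$$S_0(z)=|\zeta+\varepsilon\alpha_1|^2+|\alpha_2|^2+(1-\varepsilon^2)^{-1}|\psi+(1-\varepsilon^2)\alpha_1|^2 .$$

Following an idea of Goodman [Go], we use a weight which is close to one but varies faster than the profile, namely $w=1+a^{-1/2}q$. It satisfies $|w'|^2+|(w\Theta)'|^2\le Caq'$. Put

$$N=K^2\int q'|z|^2 .$$

From (2.3) and (5.1), after multiplication by $k^2$, we get

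$$(5.3)\qquad k^2\int a^{-1/2}q'S_0(z)+|\nabla\psi|^2+|\Sigma(\nabla\alpha)|^2\le CN .$$

**c)** Differentiate (3.2) in $x$. We have

$$z'=Z+O(q'|z|),\qquad (\operatorname{tr}J)'=\operatorname{div}y,\qquad J'=\nabla y-ikq'\psi\,e_1\otimes e_2,$$

as well as $\rho'=O(\delta q')$ and $(\rho\Theta)'=q'-\nu q''$. Therefore $Z$ solves (2.2), with right hand sides satisfying

$$|f_0|+|f_3|+|f-q'\chi e_1|\le Cq'\big(K|z|+\delta|Z|+|\nabla\chi|\big),\qquad |F|\le q'K|z| .$$

On the other hand,

$$S_x(Z)=q'\big(|\chi|^2-|\eta|^2+2\operatorname{Re}(\chi\bar y_1)\big)+O(a+\delta)\,q'|Z|^2 .$$

The terms in $\chi\bar y_1$ on the two sides of (2.3) cancel, and there remains

$$\int a^{-1/2}q'S_0(Z)+wq'(|\chi|^2-|\eta|^2)+c\big(|\nabla\chi|^2+|\Sigma(\nabla y)|^2\big)\le C\int q'\big((\sqrt a+\delta)|Z|^2+K|z||Z|\big)+CN .$$

Now $|\eta|^2\le2S_0(Z)+2\varepsilon^2|Z|^2$ and $|Z|^2\le C(S_0(Z)+|\chi|^2)$. For $a$ and $\delta$ small we conclude that

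$$(5.4)\qquad \int a^{-1/2}q'S_0(Z)+q'|Z|^2+|\nabla\chi|^2+|\Sigma(\nabla y)|^2\le CN .$$

**d)** Call a function $\phi$ *negligible* if $\int q'|\phi|^2\le C\sqrt a\,N$. By (5.3) and (5.4), the following are negligible:

$$\eta+\varepsilon y_1,\quad y_2,\quad \chi+(1-\varepsilon^2)y_1,\qquad k(\zeta+\varepsilon\alpha_1),\quad k\alpha_2,\quad k\big(\psi+(1-\varepsilon^2)\alpha_1\big).$$

By linear combination, so are $y_1+\varepsilon\eta+\chi$ and $k(\alpha_1+\varepsilon\zeta+\psi)$. The functions $aZ$ and $aKz$ are negligible. So are $\Delta\psi$ and $\operatorname{div}\Sigma(J)$, since their squared $L^2$ norms are at most $CN$ and $q'\le a^2$. The equations (3.2) then show that

$$\lambda\zeta,\qquad\lambda\alpha_1,\qquad\lambda\psi,\qquad\lambda\alpha_2+ik\alpha_1$$

are negligible.

If $|\lambda|\ge k$, it follows that $k\alpha_1$ is negligible, hence $\lambda\alpha_2$, hence $\lambda z$. If $|\lambda|\le k$, then $\lambda\alpha_2$ is negligible, hence $k\alpha_1$, hence $kz$. In both cases $N\le C\sqrt a\,N$. Since $N>0$, this bounds $a$ from below. $\square$

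## 6 Proof of Theorem 4.2

**a)** Write $\mathcal P_\pm=s^2+ns+Pn$, with $s=\lambda-\xi$, $n=k^2-\xi^2$ and $P=1\pm a$. If $P>0$, the argument of Lemma 3.1 shows that there is no imaginary root for $\operatorname{Re}\lambda\ge0$ and $K>0$. As $\lambda\to+\infty$ the roots are asymptotic to $\lambda$ and $\pm\sqrt\lambda$. Thus one root has negative real part and two have positive real part. If $P=0$, that is for $\mathcal P_-$ with $a=1$, the roots are $\lambda$ and $-\frac12\pm(\frac14+\lambda+k^2)^{1/2}$, and they satisfy (4.2).

It remains to exclude a root of $\mathcal P_-$ with $\operatorname{Re}\xi=-r$ and $0<r<a$. For such a root $\operatorname{Re}s=r$ and

$$\xi^2=k^2+\frac{s^2}{P+s}.$$

Let $\sigma=P+r$, so that $r\le\sigma<1$. Write $\sqrt{P+s}=X+iY$, with $X=(\sigma+Y^2)^{1/2}$. Then

$$\operatorname{Re}\frac{s}{\sqrt{P+s}}=X\,\frac{r+2Y^2}{\sigma+2Y^2}\ge\frac r{\sqrt\sigma}>r .$$

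Adding $k^2\ge0$ to a complex number does not decrease the modulus of the real part of its square root. Hence $|\operatorname{Re}\xi|>r$, which is absurd. This proves (4.2).

**b)** Consider a nonzero solution of (4.1) which tends to zero at $+\infty$. Since $\lambda$ is imaginary, $\psi\equiv0$ would imply $\zeta=\alpha=0$. So $\psi\not\equiv0$. Eliminating $\alpha$ gives

$$(6.1)\qquad \mathcal P_0(\partial_x)\psi-q\Delta\psi-q'\psi'-\lambda q'\psi=0,$$

where $\mathcal P_0(\xi)=\xi^3-\lambda\xi^2-(2\lambda+k^2)\xi+\lambda^2+(1+\lambda)k^2$. Note that $\mathcal P_\pm=\mathcal P_0\pm a(k^2-\xi^2)$.

We make a substitution of Cole–Hopf type. Here $\ell=(1+e^{-ax})^{-1}$, so that $\ell'=a\ell(1-\ell)$ and $q=a(2\ell-1)$. For a differential operator $A$, define

$$A^\sharp\psi=\ell^{-1}A(\ell^2\psi),\qquad A^\flat\psi=(1-\ell)^{-1}A\big((1-\ell)^2\psi\big).$$

By Leibniz' rule, for $A=1,\ \partial_x,\ \partial_x^2,\ \partial_x^3$, the sum $A^\sharp+A^\flat$ equals respectively

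$$1,\qquad\partial_x,\qquad\partial_x^2+q',\qquad\partial_x^3+3q'\partial_x+3q'' .$$

For $A=1$ and $A=\partial_x^2$, the operator $a(A^\sharp-A^\flat)$ equals respectively $q$ and $q\partial_x^2+4q'\partial_x+3q''$. Adding these up, we see that (6.1) is exactly

$$\mathcal P_+(\partial_x)^\sharp\psi+\mathcal P_-(\partial_x)^\flat\psi=0 .$$

In terms of $\phi=\ell^2\psi$, this is the generalized hypergeometric equation

$$(6.2)\qquad \mathcal P_+(\partial_x)\phi+e^{-ax}\,\mathcal P_-(\partial_x-2a)\phi=0 .$$

**c)** By (4.2), the solutions of (6.2) which tend to zero at $+\infty$ form a line. Expanding in powers of $e^{-ax}$, one finds that it is spanned by

$$\phi=e^{\xi_1^+x}\,{}_3F_2\big(A_1,A_2,A_3;B_2,B_3;-e^{-ax}\big),\qquad A_j=2+\frac{\xi_j^--\xi_1^+}{a},\quad B_j=1+\frac{\xi_j^+-\xi_1^+}{a}.$$

We have $\operatorname{Re}A_1<\operatorname{Re}A_j$ for $j=2,3$. In this case the classical connection formula ([DLMF], §§16.5 and 16.8) states that, as $t\to+\infty$,

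$$t^{A_1}\,{}_3F_2(A_1,A_2,A_3;B_2,B_3;-t)\longrightarrow\prod_{j=2,3}\frac{\Gamma(B_j)\,\Gamma(A_j-A_1)}{\Gamma(A_j)\,\Gamma(B_j-A_1)} .$$

The limit is the first residue of the Mellin–Barnes integral. When $-A_1$ is a nonnegative integer, it is the leading coefficient of the terminating series.

Since $\ell^2\sim e^{2ax}$ at $-\infty$, this gives the formula in (4.3). By (4.2), all eight arguments of the Gamma functions have positive real part. Therefore $\mathcal D\ne0$. $\square$

## 7 Proof of Theorem 4.3

We argue by contradiction. Consider a sequence of modes with $\delta\to0$, $a\ge a_0$, $\lambda\in i\mathbb R$ and $0<K\le K_0$. We omit the index and extract subsequences freely. Thus

$$(a,\lambda,k)\to(\underline a,\underline\lambda,\underline k),\qquad a_0\le\underline a\le1 .$$

Constants may now depend on $a_0$ and $K_0$. Let $b=a_0/4$. By Lemma 2.1, $q$ converges uniformly to $\underline a\tanh(\underline ax/2)$, and $q'\le Ce^{-2b|x|}$.

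**a)** We first remove the two fast viscous directions. Define $\hat z=(\hat\zeta,\hat\alpha,\psi)=\mathcal T(x)z$ by

$$\hat\zeta=\zeta+\varepsilon(q-a)\alpha_1+\varepsilon\big(\tilde\Theta_+-\tilde\Theta+\tfrac12(q-a)^2\big)\psi,\qquad\hat\alpha=\alpha+(q-a)\psi e_1 .$$

The real matrices $\mathcal T^{\pm1}$ are bounded, $\mathcal T(+\infty)=\operatorname{Id}$, and (3.1) gives $\hat z'=\mathcal TZ$. With $U=(\hat z,\chi)\in\mathbb C^5$ and $\Lambda=\operatorname{diag}(\nu,\mu)$, the equations (3.2), (3.3) take the form

$$U'=G_1U+G_2y,\qquad(\operatorname{Id}+\Lambda\partial_x)y=G_3U+G_4y .$$

The $G_j$ are polynomial in $(\lambda,k)$. They are uniformly bounded in the Banach space $\mathcal B$ of continuous matrices with a limit $G_+$ at $+\infty$, normed by

$$\sup|G|+\sup e^{2bx}|G-G_+| .$$

In addition, $G_4=O(\delta)$ in $\mathcal B$, and $G_3'$ is bounded. At $(\lambda,k)=0$, the matrices $G_1$ and $G_3$ vanish on the subspace $\{\chi=0\}$.

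As usual in singular perturbation theory [Ch], we solve the Riccati equation

$$(\operatorname{Id}+\Lambda\partial_x)R=G_3+G_4R-\Lambda R(G_1+G_2R).$$

For $0<\sigma\le\nu$, the operator $(1+\sigma\partial_x)^{-1}\phi=\int_0^\infty e^{-t}\phi(x-\sigma t)\,dt$ has norm at most $2$ on $\mathcal B$. For small $\delta$, the contraction principle gives a solution $R$ which is bounded in $\mathcal B$ and uniformly Lipschitz in $(\lambda,k)$ with values in $\mathcal B$. It satisfies $\sup|R-G_3|=O(\delta)$. At $(\lambda,k)=0$ it vanishes on $\{\chi=0\}$, because the iteration preserves this property.

The function $\tilde y=y-RU$ satisfies

$$(7.1)\qquad(\operatorname{Id}+\Lambda\partial_x)\tilde y=(G_4-\Lambda RG_2)\tilde y=O(\delta)\tilde y .$$

For a mode it is bounded, and hence it vanishes. Thus our modes solve

$$(7.2)\qquad U'=GU,\qquad G=G_1+G_2R .$$

The matrix $G$ converges uniformly on $\mathbb R$ to the matrix $\underline G$ of (4.1), written in the unknown $U$. By comparison with $(\lambda,k)=0$, we also have

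$$(7.3)\qquad|\hat z'|+|y|+e^{2bx}|(G-G_+)U|\le C(|\chi|+K|U|),\qquad\chi'=(q+O(\delta))\chi+O(K|U|).$$

These are bounds on the matrices, so they hold for every vector $U$.

**b)** In the unknowns $(U,\tilde y)$, the limiting $7\times7$ matrix at $+\infty$ is block triangular. The block coming from (7.1) has two eigenvalues with negative real part. By Lemma 3.1, $G_+$ therefore has exactly one eigenvalue $\xi$ with $\operatorname{Re}\xi<0$, and its other eigenvalues have positive real part. Let $r=(z_+,\chi_+)$ be a unit eigenvector for $\xi$.

The solutions of (7.2) which are bounded at $+\infty$ form a line. After normalization, $V=e^{-\xi x}U$ is the solution of the Volterra equation

$$V(x)=r-\int_x^\infty e^{(x-t)(G_+-\xi)}(G(t)-G_+)V(t)\,dt .$$

The spectrum of $G_+-\xi$ lies in the closed right half plane, so the exponential is bounded by $C(1+t-x)^4$. By Gronwall's lemma and (7.3),

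$$(7.4)\qquad|e^{-\xi x}U(x)-r|\le C(|\chi_+|+K)e^{-bx}\qquad(x\ge0).$$

At $-\infty$, the matrix $\underline G$ has no eigenvalue on the line $\operatorname{Re}\xi=-b$. This follows from (4.2) when $(\underline\lambda,\underline k)\ne0$. Otherwise its eigenvalues are $0$ and $-\underline a$. By the roughness of exponential dichotomies [Co], the equation for $e^{bx}U$ has a dichotomy with uniform constants on a fixed half line $x\le-X$. Since $e^{bx}U$ is bounded there, and $|U(-X)|\le C$ by (7.4), we get

$$(7.5)\qquad|U(x)|\le Ce^{b|x|}\qquad(x\le0).$$

**c)** Suppose that $(\underline\lambda,\underline k)\ne0$. Then $\xi$ converges to the root $\xi_1^+$ of Theorem 4.2, and $U$ converges locally uniformly to a solution of (4.1). By (7.4) this solution is nonzero and decays at $+\infty$. By (7.5) it is $O(e^{b|x|})$ at $-\infty$. But Theorem 4.2 says that it grows at least like $e^{\underline a|x|}$, and $\underline a>b$. Hence this case is impossible, and $K\to0$.

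**d)** Apply (7.3) to $r$, at $x=+\infty$. It gives $(\xi-a+O(\delta))\chi_+=O(K)$. Since $\operatorname{Re}\xi<0$, we deduce that $\chi_+=O(K)$. Thus $|z_+|\to1$, and (7.3) gives $\xi=O(K)$.

Near $-\infty$, the coefficient of $\chi$ in its equation has real part at most $-2b$. Integrating from $-\infty$ and using (7.5), we get $\chi=O(Ke^{b|x|})$ for $x\le0$. With (7.3) and (7.4), this yields

$$(7.6)\qquad|\hat z-z_+|+|y|+|\chi|\le CKe^{b|x|}\qquad(x\in\mathbb R).$$

We now pair (3.2) with the derivative of the profile. Multiply the equations for $\zeta$, $\alpha_1$ and $\psi$ by $\varepsilon\rho q'$, $-q'$ and $\tilde\Theta'$ respectively, and add. By (2.1),

$$\rho'=\varepsilon^2\rho^2q',\qquad(\rho\Theta)'=q'-\nu q'',\qquad\tilde\Theta''=\tilde\Theta'-(1+q)q' .$$

Consequently the terms in $\eta$, $y_1$ and $\chi$ add up to the derivative of $\nu q'y_1-\tilde\Theta'\chi$. After integration, (7.6) gives

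$$\lambda\int\rho\big(\varepsilon\rho q'\zeta-q'\alpha_1+\tilde\Theta'\psi\big)-ik\int(\rho\Theta)'\alpha_2=O(K^2).$$

Replace $z$ by $\mathcal T^{-1}z_+$, using (7.6) again, and divide by $2a$. We obtain

$$(7.7)\qquad\lambda(c_0\zeta_++c_1\alpha_{1,+}+c_2\psi_+)-ik\alpha_{2,+}=O(K^2),$$

where the $c_j$ are *real* and $(c_0,c_1,c_2)\to(0,-1,1-\underline a)$.

**e)** The function $e^{\xi x}z_+$ solves (3.2) with the coefficients frozen at $+\infty$. Thus $s=\lambda\rho_+-\xi$ and $n=k^2-\xi^2$ satisfy (3.4). We claim that $|s|\ge cK$.

If $s=o(K)$, then $n=(k^2+\rho_+^2|\lambda|^2)(1+o(1))$. Equation (3.4) then gives either $s=-\mu n$, or

$$s=-\frac{\varepsilon^2P_+n^2}{P_+n+(s+n)(s+\nu n)}=-\varepsilon^2n\,(1+o(1)).$$

In both cases $\operatorname{Re}s<0$. This contradicts $\operatorname{Re}s=-\operatorname{Re}\xi>0$ and proves the claim.

Therefore the second factor of (3.4) vanishes. Dividing it by $s$, we find first that $s^2+P_+n=O(K^3)$, and then that

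$$(7.8)\qquad s^2+P_+n+(1+\nu-\varepsilon^2)sn=O(K^4).$$

With $\vartheta=(\xi\alpha_{1,+}+ik\alpha_{2,+})/s$, the frozen equations give

$$\zeta_+=\varepsilon\rho_+\Theta_+\vartheta,\qquad\psi_+=(1-\varepsilon^2)\rho_+\vartheta+O(K),\qquad\alpha_+=\frac{P_+\vartheta}{s}(\xi,ik)+O(K).$$

In particular $|\vartheta|\ge c$. Substituting in (7.7), we get

$$(7.9)\qquad\lambda(c_3s+c_1\xi)+k^2=O(K^3),$$

where $c_3$ is real and tends to $(1-\underline a)/(1+\underline a)$.

**f)** Write $\lambda=iK\tau$, $k=K\check k$ and $\xi=iK\omega$. Then $\tau$ is real, $|\tau|+\check k=1$, $\omega$ is bounded and $\operatorname{Im}\omega>0$. Equations (7.9) and (7.8) become

$$(7.10)\qquad\check k^2=\tau\big(c_3\rho_+\tau+(c_1-c_3)\omega\big)+O(K),$$

$$(7.11)\qquad P_+(\omega^2+\check k^2)-(\rho_+\tau-\omega)^2+iK(1+\nu-\varepsilon^2)(\rho_+\tau-\omega)(\omega^2+\check k^2)=O(K^2).$$

Let $\tau_*,k_*,\omega_*$ be the limits of $\tau,\check k,\omega$. By (7.10), $\tau_*\ne0$. The coefficients in (7.10) are real, and $c_1-c_3\to-2/(1+\underline a)$. Hence $\operatorname{Im}\omega=O(K)$, and we may assume that

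$$K^{-1}\operatorname{Im}\omega\to\iota\in[0,\infty).$$

The limits of (7.10) and (7.11) are

$$(1+\underline a)k_*^2=\tau_*\big((1-\underline a)\tau_*-2\omega_*\big),\qquad(1+\underline a)(\omega_*^2+k_*^2)=(\tau_*-\omega_*)^2 .$$

Eliminating $k_*$ gives $\omega_*^2=\tau_*^2$. Since $|s|\ge cK$, we must have $\omega_*=-\tau_*$.

Finally, take the imaginary part of (7.11), divide it by $K$ and pass to the limit:

$$0=2(\tau_*+\underline a\,\omega_*)\iota+(\tau_*-\omega_*)(\omega_*^2+k_*^2)=2\tau_*\big((1-\underline a)\iota+\tau_*^2+k_*^2\big).$$

This is impossible, because $\tau_*\ne0$, $\iota\ge0$ and $\underline a\le1$. The contradiction proves Theorem 4.3, and with it Theorems 3.2 and 1.1. $\square$

**Remark 7.1.** In the last formula, the factor $1-\underline a$ measures the margin of inviscid stability, which is lost at infinite Mach number. The term $\tau_*^2+k_*^2$ is the damping of sound by heat conduction. It is this term which makes $\delta_0$ independent of the shock.
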